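\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CSP}{\mathrm{CSP}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Str}{\textsc{Straighten}}
\newcommand{\Rnd}{\textsc{Round}}

\title{Multi-pass streaming complexity of binary constraint satisfaction:\\ a dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The memory needed to decide a constraint satisfaction problem (CSP) in one pass over its constraints was recently determined (Sharma--Velusamy, 2026; Brakensiek--Putterman--Sharma--Velusamy, 2026). We prove a multi-pass dichotomy for all binary constraint languages over finite domains, and so for $H$-colouring and list $H$-colouring for every digraph $H$. We define two finite systems of polymorphisms, called ladders and guard chains. If the core of the language has both, then satisfiability of an instance with $n$ variables can be decided deterministically with $O(1)$ passes and $O(n\log n)$ bits. Otherwise every randomized algorithm with $o(\sqrt{\log n})$ passes needs $n^{2-o(1)}$ bits. The criterion is decidable. The algorithm repeatedly retracts the instance along endomorphisms, which it finds by solving simpler auxiliary instances, until spanning forests capture all the constraints.
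\end{abstract}

\section{Introduction}

A constraint language $\Gamma$ is a finite set of relations on a finite domain, and $\CSP(\Gamma)$ asks whether a list of constraints from $\Gamma$ on $n$ variables can be satisfied. We call $\Gamma$ \emph{binary} if its relations have arity at most two. Binary languages express graph colouring, 2-SAT, reachability, label cover, and $H$-colouring and list $H$-colouring for any digraph $H$. The theorem of Bulatov and Zhuk \cite{bul,zhuk} classifies the time complexity of $\CSP(\Gamma)$ by the polymorphisms of $\Gamma$. Here the constraints arrive as a stream and the resource is memory. A binary instance can be stored in $O(n^2)$ bits, and we ask when much less will do.

For one pass the answer is known. Sharma and Velusamy \cite{sv}, and Brakensiek, Putterman, Sharma and Velusamy \cite{bpsv}, showed that the space required is, up to a logarithmic factor, the non-redundancy of the core. For binary languages non-redundancy is at most linear when all relations are rectangular, and quadratic otherwise \cite{bck}. Streams with deletions are treated, for Boolean languages, in \cite{bsv}.

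Further passes change the answer. Clauses $u\vee v$ together with unit clauses need $\Omega(n^2)$ bits in one pass, but only $O(n)$ bits in two, since the unit clauses can be read first. Clauses $u\Rightarrow v$ with unit clauses express directed reachability, which stays hard for a growing number of passes \cite{ckpssy}. Multi-pass classifications are known for exact Boolean optimisation \cite{kpsy} and for approximate optimisation \cite{fmw}. For satisfiability, to our knowledge, none was known, even for list $H$-colouring.

\textbf{Our results:} We use the usual model for streaming CSPs. The stream is in arbitrary order and may repeat constraints. Space is the number of bits retained between stream items, and computation between items is unrestricted. Randomized algorithms err with probability at most $1/3$, and hidden constants depend on $\Gamma$. Ladders and guard chains are introduced in Definition~\ref{def-main}.

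\begin{theorem}\label{main}
Let $\Gamma$ be a binary constraint language.
\begin{enumerate}
\item If the core of $\Gamma$ has a ladder and a guard chain, then $\CSP(\Gamma)$ has a deterministic streaming algorithm with $O(1)$ passes and $O(n\log n)$ bits.
\item If it has no ladder, then every randomized algorithm with $o(\sqrt{\log n})$ passes needs $n^{2-o(1)}$ bits.
\item If it has no guard chain, then every randomized algorithm with $p\le n^{1/3}$ passes needs $\Omega(n^2/(p^4\log^2 n))$ bits.
\end{enumerate}
It is decidable whether the core has a ladder and whether it has a guard chain.
\end{theorem}

Neither condition implies the other. In particular, reachability is not the only obstruction: a three-element language with a ladder can encode pointer chasing on almost $n^2$ pointers. Both conditions follow from a Hagemann--Mitschke chain of polymorphisms. Hence the easy side includes all list $H$-colouring problems on the logspace side of the dichotomy of Egri, Hell, Larose and Rafiey \cite{ehlr}. It also includes NP-complete problems, such as label cover.

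\textbf{Our techniques and outline:} Section~\ref{sec-prelim} defines the two conditions and proves part~2. A ladder weakens a Hagemann--Mitschke chain \cite{hm} in the way that the partial Mal'tsev operation of \cite{lw,bck} weakens a Mal'tsev operation.

Section~\ref{sec-alg} describes the algorithm. It shrinks the domains by endomorphisms of the instance, obtained as solutions of an auxiliary instance on variable--value pairs. This device is due to Mar\'oti \cite{maroti}. Testing the removal of a value on an auxiliary instance with smaller lists, so that the recursion has constant depth, is the method of \cite{ehlr}. In a stream, however, the tests for all variables must share the same few passes. We therefore simplify a single auxiliary instance in a way that preserves the outcome of every test, and the guard chain makes this possible.

Section~\ref{sec-correct} proves correctness. A second difficulty arises there: the endomorphisms we find may be permutations, which shrink nothing. We deal with it by a lemma on groupoids, whose proof adapts the absorption argument of Barto and Kozik \cite{bk} (see also \cite{zhuk-strong}). Section~\ref{sec-algebra} proves part~3 and treats Hagemann--Mitschke chains. Section~\ref{sec-remarks} gives examples and open problems.

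\section{Preliminaries}\label{sec-prelim}

Let $\Gamma$ have domain $D$, and put $q=|D|$ and $m=q!$. Then $f^m\circ f^m=f^m$ for every self-map $f$ of a set with at most $q$ elements. We replace each unary relation $U$ by $U\times U$. Passing to the core does not change which instances are satisfiable, so we assume that $\Gamma$ is a core, that is, all its endomorphisms are automorphisms.

An \emph{instance} $I$ has a nonempty domain $D_u\subseteq D$ for each variable $u$, and constraints $(u,v,R)$ with $R\subseteq D_u\times D_v$. Each constraint is considered together with its converse. A \emph{polymorphism} of $I$ is a family $\theta=(\theta_u)$ of operations of equal arity on the sets $D_u$ such that $(\theta_u,\theta_v)$ preserves $R$ for every constraint $(u,v,R)$. We usually omit the subscripts. An \emph{endomorphism} is a unary polymorphism. Polymorphisms of higher arity are assumed \emph{idempotent}, $\theta(a,\dots,a)=a$, unless we say otherwise.

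When a constraint is fixed, we write $a\sim a'$ for $(a,a')\in R$ and call $a,a'$ \emph{neighbours}. A \emph{zigzag} is a tuple $(a,a',c,c')$ with
\[
a\sim a',\qquad c\sim a',\qquad c\sim c'.
\]
The constraint is \emph{rectangular} if $a\sim c'$ for each of its zigzags. For binary polymorphisms $\varphi,\psi$ and ternary polymorphisms $\pi,\pi'$ we write
\begin{align*}
\varphi\to\psi &\quad\text{if } \varphi(a,c)\sim\psi(a',c') \text{ for every zigzag},\\
\pi\Rightarrow\pi' &\quad\text{if } \pi(b,a,c)\sim\pi'(b',a',c') \text{ for every zigzag and all } b\sim b',
\end{align*}
in every constraint and its converse. The same notation applies to polymorphisms of $\Gamma$, with its relations in place of constraints. The binary projections are denoted by $x$ and $y$.

\begin{definition}\label{def-main}
A \emph{ladder} is a sequence of binary polymorphisms $x=\varphi_0\to\varphi_1\to\dots\to\varphi_k=y$.

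A \emph{guard chain} consists of binary polymorphisms $x=\gamma_0,\gamma_1,\dots,\gamma_\ell=y$ and ternary polymorphisms $\pi_j\Rightarrow\pi_j'$, for $1\le j\le\ell$, such that
\[
\pi_j(x,y,y)=\pi'_j(x,y,y)=\gamma_j
\qquad\text{and}\qquad
\pi_j(x,x,y),\ \pi'_j(x,y,x)\in\{\gamma_0,\dots,\gamma_{j-1}\}.
\]
\end{definition}

Repetitions among the $\varphi_i$ or the $\gamma_j$ can be removed, so both conditions can be checked for $\Gamma$ by a finite search.

Put $\varphi^*(x,y)=\varphi(y,x)$. The \emph{stabilisation} of $\varphi$ is $\varphi^\infty(x,y)=\varphi(x,\varphi(x,\dots\varphi(x,y)\dots))$, with $m$ occurrences of $\varphi$. It is \emph{stable}, by which we mean that it satisfies $\psi(x,\psi(x,y))=\psi(x,y)$.

\begin{lemma}\label{rules}
\begin{enumerate}
\item[(a)] Always $\varphi\to\varphi$ and $y\to x$. We have $x\to y$ if and only if all constraints are rectangular.
\item[(b)] If $\varphi\to\psi$, then $\psi^*\to\varphi^*$.
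\item[(c)] If $\varphi\to\psi$ and $\varphi'\to\psi'$, then $\varphi'(x,\varphi)\to\psi'(x,\psi)$. In particular $\varphi^\infty\to\psi^\infty$.
\item[(d)] If $x\to\varphi$ and $a,c$ have a common neighbour, then every neighbour of $a$ is a neighbour of $\varphi(a,c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (d) restate the definition. If $(a,a',c,c')$ is a zigzag, then $(c',c,a',a)$ is a zigzag of the converse, which gives (b). Also $\varphi(a,c)\sim\varphi(a',a')=a'$. So if $\varphi\to\psi$, then $(a,a',\varphi(a,c),\psi(a',c'))$ is a zigzag, which gives (c).
\end{proof}

In our lower bounds we may use constraints $u=v$ and $u=a$, for $a\in D$, provided they are fixed before the stream begins. Indeed, add a copy of $\Gamma$ on $q$ new variables and merge variables as prescribed. A solution induces an automorphism on the copy, and can be composed with its inverse.

Let $\cF_r$ be the set of idempotent $r$-ary polymorphisms of $\Gamma$. An \emph{$r$-block} is a set of variables indexed by $D^r$, constrained so that its solutions are exactly the members of $\cF_r$. A condition $\varphi\to\psi$ or $\pi\Rightarrow\pi'$ between two blocks is a conjunction of $O(1)$ constraints from $\Gamma$. It needs \emph{no new variables}.

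\begin{theorem}\label{no-ladder}
If $\Gamma$ has no ladder, then every randomized algorithm for $\CSP(\Gamma)$ with $o(\sqrt{\log n})$ passes needs $n^{2-o(1)}$ bits.
\end{theorem}
\begin{proof}
Chen et al.\ \cite{ckpssy} prove this bound for $s$--$t$ reachability in $n$-vertex digraphs. Take a $2$-block $\varphi_v$ for each vertex $v$, and fix $\varphi_s=x$ and $\varphi_t=y$. When an arc $uv$ arrives, impose $\varphi_u\to\varphi_v$. If $t$ is reachable from $s$, then a solution would contain a ladder. If it is not, give the value $x$ to the vertices reachable from $s$ and $y$ to the others. This is a solution by Lemma~\ref{rules}(a). The instance has $O(n)$ variables.
\end{proof}

In Sections~\ref{sec-alg} and~\ref{sec-correct}, \textbf{$\Gamma$ has a fixed ladder and a fixed guard chain}. Every instance considered there comes with a ladder and a guard chain of the same lengths $k$ and $\ell$. For the input instance they are those of $\Gamma$.

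\section{The Streaming Algorithm}\label{sec-alg}

The algorithm stores the domains and the tables of a bounded number of polymorphisms, which takes $O(1)$ bits per variable. It reads the stream only through the following standard procedure.

\begin{lemma}\label{forest}
Suppose all constraints of an instance with $n$ variables are rectangular. In one pass we can keep $O(n)$ of them that have the same solutions as the whole instance.
\end{lemma}
\begin{proof}
For each $R\subseteq D\times D$, regard the constraints $(u,v,R)$ as edges of a bipartite graph on two copies of the variable set, and maintain a spanning forest. An omitted edge joins the ends of an odd path in the forest. By rectangularity and induction on its length, this path implies the omitted constraint.
\end{proof}

We make the input rectangular by a \emph{reduction}, which is a sequence of steps of two kinds.
\begin{itemize}
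\item \emph{Retracting} by an endomorphism $e$ with $e\circ e=e$ replaces each $D_u$ by $e(D_u)$ and each stored polymorphism $\theta$ by $e\circ\theta$.
\item \emph{Pruning} by a set $F$ of kept constraints replaces each $D_u$ by the set of values taken at $u$ by solutions of $F$. If $F$ has no solution, we report that the instance is unsatisfiable.
\end{itemize}
Constraints and operations are restricted to the new domains. This makes sense after pruning because polymorphisms preserve the solutions of $F$. Both steps preserve satisfiability, idempotence, the relations $\to$ and $\Rightarrow$, and the identities of Definition~\ref{def-main}.

Suppose that each domain carries a quasi-order $\preceq$. A binary polymorphism $\theta$ is \emph{rising} if $a\preceq\theta(a,c)$ for all $a,c$. A reduction is \emph{rising} if $a\preceq e(a)$ for each of its retractions $e$. Applying these retractions in turn gives the following fact.
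\begin{itemize}
\item[$(*)$] Suppose a rising reduction prunes only by subsets of $F$. For every solution $f$ of $F$ there is a solution $f'$ of $F$ in the reduced domains with $f(u)\preceq f'(u)$ for all $u$.
\end{itemize}

The recursion is governed by the \emph{weight} of a binary polymorphism $\theta$. It is the maximum, over all $u$ and $b\in D_u$, of
\[
\begin{cases}
2|\theta(b,D_u)| & \text{if } \theta(b,D_u)\ne D_u,\\
2|D_u|-1 & \text{if } \theta(b,D_u)= D_u.
\end{cases}
\]
The weight is less than $2q$, and is at most $2$ exactly when $\theta=x$. Neither the weight nor any size $|\theta(b,D_u)|$ increases under a reduction step, or when $\theta$ is replaced by an operation $\theta(x,\eta)$ such as $\theta^\infty$.

\medskip
\noindent\textbf{Procedure} $\Str(I,\theta,\xi,\preceq)$

\noindent\emph{Input:} an instance $I$ with quasi-orders $\preceq$, and polymorphisms $\theta\to\xi$ with $\theta$ rising.

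\noindent\emph{Effect:} applies a rising reduction to $I$ and returns $\xi'$ such that $x\to\xi'$ in the reduced instance. The operation $\xi'$ arises from $\xi$ by the reduction steps and by stabilisations.
\begin{enumerate}
\item Put $\theta_i=\theta(x,\varphi_i)^\infty$ for $1\le i\le k$, and $\theta_{k+1}=\xi^\infty$.
\item For $i=1,\dots,k$: while $\theta_i\ne x$, run $\Rnd(i)$.
\item Return $\theta_{k+1}$.
\end{enumerate}

The algorithm for $\CSP(\Gamma)$ calls $\Str(I,y,y,\preceq)$, where $a\preceq c$ for all $a,c$. Reductions and stabilisations leave $y$ unchanged, so afterwards $x\to y$ and the instance is rectangular. We then apply Lemma~\ref{forest} and solve the kept constraints by exhaustive search.

The following invariant will hold whenever the loop condition is tested.
\begin{itemize}
\item[$(**)$] We have $x\to\theta_i\to\dots\to\theta_{k+1}$, and these operations are stable. Moreover, $\theta_i,\dots,\theta_k$ are rising and have weight at most that of $\theta$.
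\end{itemize}
It holds initially by Lemma~\ref{rules}(c). When $\theta_i=x$, it passes from $i$ to $i+1$. At the end it gives $x\to\theta_{k+1}$, as required.

\subsection{The Procedure $\Rnd$}

Write $a\cdot c$ for $\theta_i(a,c)$, and let $\omega\ge3$ be the weight of $\theta_i$. The round is \emph{even} or \emph{odd} according to the parity of $\omega$.

\medskip
\noindent\textbf{Step 1: choose a stable polymorphism $\rho$.} For $b\in D_u$ we write $U_b=\rho(b,D_u)$, leaving $u$ implicit. We will always have $b\in U_b\subseteq b\cdot D_u$. In an even round, let $\rho=\theta_i$.

In an odd round, let $\omega=2d-1$. Call $(u,b)$ \emph{critical} if $|D_u|=d$ and $b\cdot D_u=D_u$. All other pairs have $|b\cdot D_u|<d$. Call $\rho$ \emph{alive} if $U_b\ne\{b\}$ for some critical pair. Start with $\rho=\theta_i$, which is alive. While there is a $j$ such that
\[
\rho_j=\rho\bigl(x,\gamma_j(x,\rho(x,y))\bigr)^\infty
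\]
is alive and different from $\rho$, replace $\rho$ by $\rho_j$. Each replacement shrinks some $U_b$ and enlarges none, so this process stops.

Define $\lambda_j:U_b\to U_b$ by $\lambda_j(a)=\rho(b,\gamma_j(b,a))$. Then $\rho_j(b,a)=\lambda_j^m(\rho(b,a))$. So, when the process stops, each index $j$ has one of two types:
\begin{itemize}
\item[(I)] $\lambda_j$ permutes $U_b$ for every pair $(u,b)$;
\item[(II)] $\lambda_j^m$ is constantly $b$ for every critical pair $(u,b)$.
\end{itemize}
The index $\ell$ has type (I). The index $0$ does not, because $\rho$ is alive. From now on $j\ge1$ is the least index of type (I).

\medskip
\noindent\textbf{Step 2: form the auxiliary instance $J$.} Its variables are the pairs $(u,b)$ with $b\in D_u$, and the domain of $(u,b)$ is $U_b$. Each constraint $(u,v,R)$ of $I$ and each $(b,b')\in R$ give a constraint
\[
\bigl((u,b),\,(v,b'),\,R\cap(U_b\times U_{b'})\bigr).
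\]
These can be generated as the stream is read. The solutions of $J$ are exactly the endomorphisms $w$ of $I$ with $w(b)\in U_b$ throughout. The identity is one of them, so $J$ is satisfiable.

A polymorphism $\chi$ of $I$ \emph{induces} the polymorphism $(a_1,\dots,a_r)\mapsto\rho(b,\chi(a_1,\dots,a_r))$ of $J$. Inducing preserves projections, the relations $\to$ and $\Rightarrow$, and the identities of Definition~\ref{def-main}. This gives $J$ its ladder and guard chain. On $U_b$ we use the quasi-order in which $a\sqsubseteq c$ unless $a\ne b$ and $c=b$.

Let $*$ be the operation induced by $\theta_i$, and put $c\circledast a=(\cdots((c*a)*a)\cdots)*a$, with $m$ occurrences of $a$. In an even round put $r=r'=y$. In an odd round put
\[
r(a,c)=\lambda_j^{m-1}\bigl(\rho(b,\pi_j(b,a,c))\bigr),\qquad
r'(a,c)=\lambda_j^{m-1}\bigl(\rho(b,\pi'_j(b,a,c))\bigr).
\]
In both cases define
\[
\sigma(a,c)=r(a,c)\circledast a,\qquad \tau(a,c)=r'(a,c)\circledast c .
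\]

\noindent\textbf{Step 3: solve $J$.} Let $\tau'$ be the result of $\Str(J,\sigma,\tau,\sqsubseteq)$. On the reduced instance call $\Str(J,(\tau')^*,y,\sqsubseteq)$, and then apply Lemma~\ref{forest}. Let $\cW$ be the set of solutions of the final instance, which is determined by the kept forests. Keep the set $F$ of constraints of $I$ that gave rise to the constraints of $J$ kept anywhere in this step.

\medskip
\noindent\textbf{Step 4: reduce $I$.} Prune $I$ by $F$, and restrict the endomorphisms in $\cW$ accordingly. Let $\cE$ be the closure of $\cW\cup\{\id\}$ under composition and the pointwise product~$\cdot$. Choose $e\in\cE$ minimising $\sum_u|e(D_u)|$. Replacing $e$ by $e^m$, we may assume $e\circ e=e$. Retract by $e$, and stabilise $\theta_i,\dots,\theta_{k+1}$.

\medskip
\noindent\textbf{Step 5: update $\theta_i$.} Let $G$ consist of the maps $e\circ w$, for $w\in\cE$, restricted to the new domains. Choose a polymorphism $h\to\theta_{i+1}$ with $h(x,g(x))=x$ for all $g\in G$, as provided by Lemma~\ref{trivialise} below. With $\cdot$ denoting the current $\theta_i$, replace $\theta_i$ by
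\[
\bigl(x\cdot h(x,x\cdot y)\bigr)^\infty .
\]

The sets $\cW$, $\cE$ and $G$ may be large, but they are used only in the computation between passes. We retain just the kept constraints and the new domains and tables.

\section{Correctness of the Algorithm}\label{sec-correct}

\subsection{Auxiliary Lemmas}

Let $(A,\cdot)$ be a finite idempotent groupoid. An \emph{ideal} is a nonempty $K\subseteq A$ with $A\cdot K\subseteq K$ and $K\cdot A\subseteq K$. For a binary relation $T$, write $T[a]=\{c:(a,c)\in T\}$. If $T$ is a reflexive subalgebra of $A^2$, then $T[a]$ is a subalgebra containing $a$.

\begin{lemma}\label{groupoid}
There is an element $z\in A$ such that, for every reflexive subalgebra $T$ of $A^2$, every ideal of $T[z]$ contains $z$.
\end{lemma}
\begin{proof}
We use induction on $|A|$, the case $|A|=1$ being trivial. Call a nonempty proper subalgebra $B$ \emph{attracting} if $t(B,A)\subseteq B$ for some term $t(x,y)$ in which $y$ occurs. If there is an attracting subalgebra, let $B$ be one. Otherwise let $Q$ be a simple quotient of $A$ with $|Q|>1$, and let $B$ be a class of the corresponding congruence. Choose $z\in B$ by induction.

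Let $K$ be an ideal of $T[z]$. It suffices to prove that $K$ meets $B$, for then $K\cap B$ is an ideal of $(T\cap B^2)[z]$. If $B$ is attracting and $c\in K$, then $t(z,c)\in K\cap B$.

So suppose $A$ has no attracting subalgebra. Then neither has $Q$. In particular, the only nonempty $X\subseteq Q$ with $Q\cdot X\subseteq X$ is $Q$ itself. Let $A'$ be $A$ or $Q$, and let $P$ be a subalgebra of $A'\times Q$ with all sets $P[a]$ nonempty. We prove two statements.

\emph{(i) If $P[c]=Q$ for some $c$, then $P=A'\times Q$.} The set $C$ of all such $c$ is a subalgebra. For $s\in Q$, the sets $\{s\}$, $Q\cdot\{s\}$, $Q\cdot(Q\cdot\{s\}),\dots$ increase by idempotence, so they reach $Q$ within $|Q|$ steps. Let $t=x\cdot(x\cdot(\cdots(x\cdot y)))$, with $|Q|$ occurrences of $x$. Then $P[t(c,a)]=Q$ for all $c\in C$ and $a\in A'$. As $C$ is not attracting, $C=A'$.

\emph{(ii) If any two elements of $Q$ lie in a common set $P[a]$, then $P=A'\times Q$.} Otherwise, by (i), there are $s_1,\dots,s_\nu$ that lie in no common $P[a]$. Take $\nu$ minimal, so that $\nu\ge3$. Let $P'$ consist of the pairs $(s,s')$ such that $s,s',s_3,\dots,s_\nu$ lie in a common $P[a]$. By idempotence this is a subalgebra of $Q^2$. It is symmetric, and $P'[s_3]=Q$ by minimality. Since $(s_1,s_2)\notin P'$, this contradicts (i).

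Now let $P$ be the image of $T$ in $A\times Q$. Let $S\subseteq Q^2$ consist of the pairs that lie in a common $P[a]$. It is a reflexive symmetric subalgebra, so its transitive closure is a congruence. If $S$ is equality, then $T[z]\subseteq B$ and we are done.

Otherwise $S$ is connected, because $Q$ is simple. If $S\ne Q^2$, then some relational power $S'$ of $S$ has $S'\ne Q^2$ and $S'\circ S'=Q^2$, contradicting (ii). So $S=Q^2$, and (ii) gives $P=A\times Q$. Thus $T[z]$ maps onto $Q$. The image of $K$ is then an ideal of $Q$, hence all of $Q$, and $K$ meets $B$.
\end{proof}

\begin{lemma}\label{trivialise}
Let $\cdot$ and $\psi$ be binary polymorphisms of an instance, with $x\to x\cdot y\to\psi$ and $\psi$ stable. Let $G$ be a group of bijective endomorphisms that is closed under the pointwise product. Then there is a polymorphism $h\to\psi$ with $h(x,g(x))=x$ for all $g\in G$.
\end{lemma}
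\begin{proof}
For $g_0\in G$, the map $g\mapsto g\circ g_0$ is an automorphism of the groupoid $(G,\cdot)$. These maps act transitively, so we may take $z=\id$ in Lemma~\ref{groupoid}.

Let $\mathcal A$ be the closure under $\cdot$ of the binary operations $y$ and $g(x)$, for $g\in G$. Its members preserve the constraints but need not be idempotent. For $\eta\in\mathcal A$ and $g\in G$, the map $\eta\langle g\rangle:a\mapsto\eta(a,g(a))$ belongs to $G$. Let $\mathcal H$ be the set of idempotent $h\in\mathcal A$ with $h\to\psi$. It contains $x\cdot y$.

We claim that $h\cdot\eta$ and $\eta\cdot h$ lie in $\mathcal H$ whenever $h\in\mathcal H$ and $\eta\in\mathcal A$ is idempotent. Take a zigzag $(a,a',c,c')$. Both $h(a,c)$ and $\eta(a,c)$ are neighbours of $a'$, and $h(a,c)\sim\psi(a',c')$. By Lemma~\ref{rules}(d), $h(a,c)\cdot\eta(a,c)\sim\psi(a',c')$. Also $(\eta(a,c),a',h(a,c),\psi(a',c'))$ is a zigzag, so
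\[
\eta(a,c)\cdot h(a,c)\sim\psi(a',\psi(a',c'))=\psi(a',c').
\]
This proves the claim.

Fix $g\in G$. The set $T=\{(\eta\langle\id\rangle,\eta\langle g\rangle):\eta\in\mathcal A\}$ is a reflexive subalgebra of $G^2$, and $T[\id]$ consists of the maps $\eta\langle g\rangle$ with $\eta$ idempotent. By the claim, $\{h\langle g\rangle:h\in\mathcal H\}$ is an ideal of $T[\id]$. Hence some $h_g\in\mathcal H$ has $h_g\langle g\rangle=\id$.

Finally, start with $h=x\cdot y$. As long as $g'=h\langle g\rangle\ne\id$ for some $g\in G$, replace $h$ by $h_{g'}(x,h(x,y))$. All maps $h\langle g\rangle$ remain in $G$, and $h\to\psi$ remains true by Lemma~\ref{rules}(c) and stability. The set of $g$ with $h\langle g\rangle=\id$ grows strictly, so we reach the desired $h$.
\end{proof}

\subsection{Analysis of $\Rnd$}

We prove that $\Str$ has the stated effect by induction on the weight of $\theta$. Consider a round that starts with $(**)$ in force, and assume that all calls of weight less than $\omega$ behave correctly.

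\begin{lemma}\label{calls}
Both calls in Step 3 have valid inputs of weight less than $\omega$. After them, all constraints of $J$ are rectangular.
\end{lemma}
\begin{proof}
First, $r$ and $r'$ are idempotent polymorphisms of $J$ with $r\to r'$. This is clear in an even round. In an odd round, $\lambda_j$ is an endomorphism of $J$, and $r(a,a)=r'(a,a)=\lambda_j^m(a)=a$ because $j$ has type (I). The relation $r\to r'$ follows from $\pi_j\Rightarrow\pi_j'$.

Next we show that $\sigma\to\tau$. We have $x\to x*y$ in $J$. By repeated use of Lemma~\ref{rules}(d), if $s$ and $a$ have a common neighbour, then every neighbour of $s$ is a neighbour of $s\circledast a$. For a zigzag $(a,a',c,c')$, the elements $r(a,c)$ and $a$ have the common neighbour $a'$, while $r'(a',c')$ and $c'$ have the common neighbour $c$. So $r(a,c)\sim r'(a',c')$ gives first $\sigma(a,c)\sim r'(a',c')$ and then $\sigma(a,c)\sim\tau(a',c')$.

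For $a\in U_b$, stability gives $b*a=a$, and hence $b\circledast a=a$. By the choice of $m$, also $(s\circledast a)\circledast a=s\circledast a$. Thus $a\ne b$ implies $s\circledast a\ne b$, which says that $\sigma$ and $\tau^*$ are rising for $\sqsubseteq$.

The property $c\sqsubseteq\tau(a,c)$ survives rising reductions and stabilisation, so $(\tau')^*$ is rising too. Once the first call has achieved $x\to\tau'$, Lemma~\ref{rules}(b) gives $(\tau')^*\to y$. The second call then achieves $x\to y$.

It remains to bound the weights. In an even round the domains of $J$ have at most $\omega/2$ elements, so every operation on $J$ has weight less than $\omega$.

In an odd round, it suffices to show that $\sigma(a,-)$ and $(\tau')^*(a,-)$ are never surjective on a domain with $d$ elements. Such a domain belongs to a critical pair $(u,b)$. For $a\ne b$ both maps miss $b$, since the operations are rising. For $a=b$, the guard chain gives indices $j_1,j_2<j$ with
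\[
r(b,c)=\lambda_j^{m-1}(\lambda_{j_1}(c)),\qquad r'(c,b)=\lambda_j^{m-1}(\lambda_{j_2}(c)).
\]
Both indices have type (II), and $d\ge2$. So there are $c_1,c_2\ne b$ with $\lambda_{j_1}(c_1)=\lambda_{j_2}(c_2)=b$. It follows that $\sigma(b,c_1)=b$ and $\tau(c_2,b)=b$. If this domain still has $d$ elements after the first call, then all retractions were the identity on it. Stabilisation preserves the equation $\tau(c_2,b)=b$, so $\tau'(c_2,b)=b$. Since $\sigma(b,b)=\tau'(b,b)=b$, neither map is injective.
\end{proof}

The next lemma shows that one solution set $\cW$ serves all variables at once.

\begin{lemma}\label{tests}
For every solution $f$ of $F$ there is a $w\in\cW$ such that $w_u(b)\ne b$ whenever $\rho(b,f(u))\ne b$.
\end{lemma}
\begin{proof}
The assignment $(u,b)\mapsto\rho(b,f(u))$ satisfies all constraints of $J$ that come from $F$, and hence all those kept in Step 3. By $(*)$, there is an assignment $w$ in the final domains that satisfies the kept constraints and has $\rho(b,f(u))\sqsubseteq w_u(b)$ throughout. The kept constraints include the final forests, so $w\in\cW$ by Lemmas~\ref{forest} and~\ref{calls}.
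\end{proof}

\begin{lemma}\label{progress}
The round applies a rising reduction to $I$ and preserves $(**)$. For every pair $(u,b)$ with $U_b\ne\{b\}$, it strictly shrinks $D_u$ or $\theta_i(b,D_u)$.
\end{lemma}
\begin{proof}
Every $w\in\cW$ is an endomorphism of $I$ with $w(b)\in b\cdot D_u$, so $b\preceq w(b)$. This property passes to compositions and pointwise products, and so to $e$. Thus Step 4 is a rising reduction, and it preserves $(**)$ by Lemma~\ref{rules}(c).

By the minimality of $e$, each $e\circ w\circ e$ with $w\in\cE$ has the same image as $e$. Hence $G$ is a group of bijective endomorphisms of the reduced instance. It is closed under the pointwise product retracted by $e$, and therefore under its stabilisation. So Lemma~\ref{trivialise} applies in Step 5.

The new $\theta_i$ is stable and has the form $x\cdot\eta(x,y)$. It is therefore rising, and its weight has not increased. Lemma~\ref{rules}(c) and the stability of $\theta_{i+1}$ show that it satisfies $x\to\theta_i\to\theta_{i+1}$. This proves $(**)$. Since $\id\cdot g\in G$ for all $g\in G$, the new operation also satisfies
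\begin{equation}\label{killed}
\theta_i(x,g(x))=x\qquad(g\in G).
\end{equation}

Now let $a\in U_b\setminus\{b\}$, and suppose that $D_u$ does not shrink. As $a$ survives pruning, some solution $f$ of $F$ has $f(u)=a$, and $\rho(b,a)=a\ne b$. Lemma~\ref{tests} gives $w\in\cW$ with $c=w_u(b)\ne b$. The element $c$ lies in the old set $\theta_i(b,D_u)$. Since $e$ is the identity on $D_u$, the map $g=e\circ w\in G$ has $g_u(b)=c$. By \eqref{killed}, the new operation has $\theta_i(b,c)=b$. A stable operation fixes its range, so $c$ is not in the new set $\theta_i(b,D_u)$, which is contained in the old one.
\end{proof}

\begin{lemma}\label{rounds}
For each $i$, the number of rounds is bounded in terms of $q$ and $\ell$.
\end{lemma}
\begin{proof}
The quantity $\sum_{b\in D_u}|\theta_i(b,D_u)|$ is at most $q^2$ and never increases. By Lemma~\ref{progress}, an even round decreases it at every $u$ where $\theta_i$ is not the first projection. Once $\theta_i$ is the first projection at $u$, it stays so. Hence there are at most $q^2$ even rounds.

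The weight never increases, so the odd rounds of a given weight $2d-1$ are consecutive. The \emph{kind} of a critical pair $(u,b)$ consists of $D_u$, the element $b$, and the tables of $\gamma_0,\dots,\gamma_\ell$ at $u$. The number of kinds is bounded in terms of $q$ and $\ell$. A pair that is critical after one of these rounds was critical before it, with the same domain and hence the same kind.

At a critical pair, stability gives $b\cdot a=a$ for all $a$. So the set $U_b$ constructed in Step 1 depends only on the kind. As $\rho$ is alive, there is a kind that occurs and for which $U_b\ne\{b\}$. By Lemma~\ref{progress}, no pair of this kind is critical after the round. Thus every such round eliminates a kind.
\end{proof}

\begin{corollary}\label{upper}
$\CSP(\Gamma)$ is decided deterministically with $O(1)$ passes and $O(n\log n)$ bits.
\end{corollary}
\begin{proof}
A call of weight at most $2$ runs no rounds, and Lemmas~\ref{calls}--\ref{rounds} give the induction step. The recursion has depth less than $2q$. Each call runs a bounded number of rounds, and each round makes two calls and one pass. Each level of recursion multiplies the number of variables by at most $q$. So there are $O(1)$ passes, each keeping $O(n)$ constraints, and the other stored data take $O(n)$ bits.
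\end{proof}

\section{Algebraic Results}\label{sec-algebra}

We now drop the standing assumption and study cores without a guard chain. A relation on $\cF_2$ is \emph{compatible} if it is closed under pointwise application of the idempotent polymorphisms of $\Gamma$. Singletons are compatible, as are projections, intersections and compositions of compatible relations. By the Galois correspondence between polymorphisms and relations \cite{bkkr,geiger}, a compatible relation can be imposed on $2$-blocks by a fixed gadget made of constraints from $\Gamma$, equalities and constants.

Consider the compatible relation
\[
\Lambda=\bigl\{\bigl(\pi(x,x,y),\,\pi'(x,y,x),\,\pi(x,y,y)\bigr):\ \pi\Rightarrow\pi',\ \pi(x,y,y)=\pi'(x,y,y)\bigr\}.
\]
Call $X\subseteq\cF_2$ \emph{closed} if $(\alpha,\beta,\gamma)\in\Lambda$ and $\alpha,\beta\in X$ imply $\gamma\in X$. A guard chain exists exactly when $y$ lies in the closure of $\{x\}$.

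A pair $(f,t)\in\cF_2^2$ is a \emph{switch} if there are $\mu_i,\mu_i'\in\cF_3$, for $i=0,1,2$, with the following properties:
\begin{itemize}
\item the pairs $(\mu_i(x,x,y),\mu_i(x,y,y))$ and $(\mu'_i(x,y,x),\mu'_i(x,y,y))$ both equal $(f,f)$ for $i=0$, $(f,t)$ for $i=1$, and $(t,t)$ for $i=2$;
\item $\mu_0\Rightarrow\mu_0'$, \ $\mu_1\Rightarrow\mu_2'$, \ $\mu_2\Rightarrow\mu_1'$ \ and \ $\mu_2\Rightarrow\mu_2'$.
\end{itemize}
For a switch, $\Lambda$ contains $(f,f,f)$, $(f,t,t)$ and $(t,f,t)$.

The switches form a compatible relation. Ternary projections show that it contains three basic pairs. For $(x,y)$, take $\mu=(\pr_1,\pr_2,\pr_3)$ and $\mu'=(\pr_1,\pr_3,\pr_2)$. For $(x,x)$, take $\pr_1$ throughout. For $(y,y)$, take all $\mu_i=\pr_3$ and all $\mu_i'=\pr_2$. Applying $f\in\cF_2$ to these pairs shows that $(f,f)$ and $(f,y)$ are always switches.

\begin{lemma}\label{signals}
Suppose $\Gamma$ has no guard chain. Then there are a closed set $X$, a switch $(f,t)$ with $f\in X$ and $t\notin X$, and a compatible binary relation $M$ such that
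\begin{enumerate}
\item[(a)] $M$ contains $(f,f)$, $(t,f)$ and $(t,t)$;
\item[(b)] if $(\alpha,\gamma)\in M$ and $\alpha\in X$, then $\gamma\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X$ be a minimal nonempty closed set avoiding $y$. It is the closure of each of its elements $s$. Thus it is the union of the sets
\[
X_0=\{s\},\qquad X_{i+1}=\{\gamma:(\alpha,\beta,\gamma)\in\Lambda\text{ for some }\alpha,\beta\in X_i\}.
\]
These increase, since $\Lambda$ contains all constant triples, and they are compatible. So $X$ is compatible.

Fix $f\in X$, and let $K$ be the compatible relation generated by $(f,f)$, $(y,f)$ and $(y,y)$. If $K$ satisfies (b), take $t=y$ and $M=K$.

Otherwise there is $(s,t)\in K$ with $s\in X$ and $t\notin X$. The reverses of the generators of $K$ are switches, so $(t,s)$ is a switch. Since $t$ is generated by $f$ and $y$, the pair $(f,t)$ is a switch as well. The relation
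\[
M_0=\{(\alpha,\gamma):(\alpha,\beta,\gamma)\in\Lambda\text{ for some }\beta\in X\}
\]
is compatible and satisfies (b). It contains $(f,f)$, $(t,t)$ and $(t,s)$, because $\Lambda$ contains $(f,f,f)$, $(t,f,t)$ and $(t,s,s)$. By induction on $i$, every element of $X_i$ is reachable from $s$ along $M_0$. In particular $f$ is. So a large enough relational power of $M_0$ can serve as $M$.
\end{proof}

\begin{theorem}\label{no-guard}
If $\Gamma$ has no guard chain, then every randomized algorithm for $\CSP(\Gamma)$ with $p\le n^{1/3}$ passes needs $\Omega(n^2/(p^4\log^2n))$ bits.
\end{theorem}
\begin{proof}
Take $X,f,t,M$ from Lemma~\ref{signals}. We represent Boolean variables by $2$-blocks, with $f$ for true and $t$ for false. A \emph{table} of size $N$ is a set of Horn clauses
\[
\alpha_i\wedge\beta_j\ \Longrightarrow\ \gamma\qquad\text{for all }(i,j)\in E,
\]
where $E\subseteq[N]^2$ and the conclusion $\gamma$ is common to all clauses. We encode it using $3$-blocks $\pi_1,\dots,\pi_N,\pi_1',\dots,\pi_N'$ and the conditions
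\[
\pi_i(x,y,y)=\pi_j'(x,y,y)=\gamma,\qquad
(\alpha_i,\pi_i(x,x,y))\in M,\qquad
(\beta_j,\pi'_j(x,y,x))\in M
\]
for all $i,j$. These use $O(N)$ variables and do not depend on $E$. For each $(i,j)\in E$ we stream the constraints expressing $\pi_i\Rightarrow\pi_j'$.

We claim that a system of tables, with some variables fixed to true and some to false, is satisfiable if and only if its encoding is. Given a solution of the encoding, declare a variable true when its value lies in $X$. This satisfies all clauses, by Lemma~\ref{signals}(b) and the closedness of $X$.

Conversely, take a Boolean solution and consider one table. If $\gamma$ is true, put $\pi_i=\mu_0$ and $\pi_j'=\mu_0'$ for all $i,j$. If $\gamma$ is false, put $\pi_i=\mu_1$ when $\alpha_i$ is true and $\pi_i=\mu_2$ otherwise, and treat the $\pi'_j$ likewise. The conditions involving $M$ hold by Lemma~\ref{signals}(a). No pair in $E$ receives $(\mu_1,\mu_1')$, so the streamed constraints hold too. This proves the claim.

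In $\kappa$-step pointer chasing, Alice and Bob hold maps $g_A,g_B:[L]\to[L]$. They start at $1$, apply $g_A,g_B,g_A,\dots$ for $\kappa$ steps, and must output the parity of the result. Mao, Yang and Zhang \cite[Corollary 1.3]{myz} prove that every randomized protocol with $\kappa-1$ rounds, Alice speaking first, and error at most $1/3$ communicates $\Omega(L/\kappa+\kappa)$ bits.

Take $\kappa=2p+1$ and $L=N^2$, with $N$ a power of two. Write a pointer as a string of $2\log N$ bits ending in its parity, and view the two halves as a pair $(i,j)\in[N]^2$. For $0\le s\le\kappa$, introduce a variable $B_{s,r,\varepsilon}$ meaning that bit $r$ of the $s$-th pointer equals $\varepsilon$. Fix to true the variables describing the initial pointer.

For each $i\in[N]$, add a Horn clause deriving a variable $\alpha_{s,i}$ from the $\log N$ variables saying that the first half of the $s$-th pointer is $i$. Define $\beta_{s,j}$ likewise from the second half. With intermediate variables, these clauses become $O(N\log N)$ tables of size one. For each $s<\kappa$ and each $r,\varepsilon$, add the table
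\[
\alpha_{s,i}\wedge\beta_{s,j}\Longrightarrow B_{s+1,r,\varepsilon}
\qquad\text{for all $(i,j)$ such that bit $r$ of $g(i,j)$ is $\varepsilon$},
\]
where $g$ is the map used in step $s+1$. In the least model of these clauses, the true variables $B_{s,r,\varepsilon}$ describe exactly the successive pointers. Fix to false the variable saying that the last pointer is odd. The system is now satisfiable if and only if that pointer is even.

The encoding has $O(pN\log N)$ variables, so we may choose $N=\Omega(n/(p\log n))$. Each table is known to one of the players. A $p$-pass algorithm with $S$ bits therefore gives a protocol with $2p$ rounds and $O(pS)$ bits. Hence $S=\Omega(N^2/p^2)$, as required.
\end{proof}

Corollary~\ref{upper} and Theorems~\ref{no-ladder} and~\ref{no-guard} together prove Theorem~\ref{main}.

A \emph{Hagemann--Mitschke chain} \cite{hm} is a sequence of ternary operations $h_1,\dots,h_s$ with $h_1(x,y,y)=x$, $h_i(x,x,y)=h_{i+1}(x,y,y)$ and $h_s(x,x,y)=y$.

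\begin{proposition}\label{HM}
A binary language with a Hagemann--Mitschke chain of polymorphisms can be decided with $O(1)$ passes and $O(n\log n)$ bits.
\end{proposition}
\begin{proof}
The chain passes to the core by retraction. A compatible relation containing $(f,f)$, $(t,f)$ and $(t,t)$ contains each pair $(h_i(f,t,t),h_i(f,f,t))$, and these pairs form a path from $f$ to $t$. For the relation $\to$, with $f=x$ and $t=y$, this path is a ladder. For the relation $M$ of Lemma~\ref{signals}, such a path would contradict (b). So there is also a guard chain.
\end{proof}

By \cite{ehlr}, list $H$-colouring for a digraph $H$ is in logspace if $H$ has such a chain of conservative polymorphisms, and is NL-hard otherwise. Proposition~\ref{HM} covers all digraphs of the first type.

\section{Additional Remarks}\label{sec-remarks}

For undirected graphs without lists, the boundary is that of Hell and Ne\v{s}et\v{r}il \cite{hn}.

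\begin{corollary}
If a graph $H$ is bipartite or has a loop, then $H$-colouring can be decided in one pass with $O(n\log n)$ bits. Otherwise it needs $n^{2-o(1)}$ bits with $o(\sqrt{\log n})$ passes.
\end{corollary}
\begin{proof}
In the first case the core is rectangular. In the second, we may assume that $H$ is a core, so no neighbourhood of a vertex is contained in that of another. If $x\to\varphi$, then Lemma~\ref{rules}(d) gives $\varphi(a,c)=a$ whenever $a,c$ have a common neighbour. So $x\to\varphi\to\psi$ implies $x\to\psi$, and a ladder would make $H$ rectangular. Every odd closed walk of length at least three could then be shortened by two, eventually giving a loop. Hence Theorem~\ref{no-ladder} applies.
\end{proof}

\begin{proposition}
Neither condition in Definition~\ref{def-main} implies the other.
\end{proposition}
\begin{proof}
Take $\le$ on $\{0,1\}$, with both constants. The zigzag $(1,1,0,0)$ shows that $\varphi\to\psi$ implies $\varphi(1,0)\le\psi(1,0)$, so there is no ladder. Taking the majority operation for $\pi_1$ and $\pi_1'$ gives a guard chain of length one. Indeed, if a zigzag has $a\sim c'$, the required adjacency holds because majority is a polymorphism. If not, then $a\ne c$ and $a'\ne c'$, and it reads $b\sim b'$.

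Next take the domain $\{0,1,2\}$ with all constants and the relations
\[
R=\{(0,0),(1,2),(2,1),(2,2)\},\qquad S=\{(0,0),(1,0),(2,2)\}.
\]
The operation $\max$ is a polymorphism. The relation $S$ is rectangular, and in $R$ every neighbour of $1$ is a neighbour of $2$. It follows that $x\to\max$, and so $x\to\max\to y$ is a ladder by Lemma~\ref{rules}(b).

We show that $\{\varphi:\varphi(0,2)=0\}$ is closed, which rules out a guard chain. Suppose $\pi\Rightarrow\pi'$ and $\pi(0,0,2)=\pi'(0,2,0)=0$. Preservation of $S$ puts $\pi(0,1,2)$ and $\pi'(0,2,1)$ in $\{0,1\}$. The zigzag $(1,2,2,1)$ of $R$ makes these two values neighbours, so both are $0$. Finally $(\pi(0,1,2),\pi(0,2,2))\in R$, so $\pi(0,2,2)=0$.
\end{proof}

The number of passes in Theorem~\ref{main} must depend on $\Gamma$. Let $\Gamma_s$ have domain $\{0,\dots,s\}\times\{0,1\}$, all constants, and the relations
\[
R_i=\{((i-1,\varepsilon),(i,\delta)):\varepsilon\le\delta\},\qquad 1\le i\le s.
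\]
Propagating the value $1$ level by level decides $\CSP(\Gamma_s)$ with $s+1$ passes and $O(n)$ bits. On the other hand, with $s+1$ copies of the vertex set of a graph, $\CSP(\Gamma_s)$ expresses that two given vertices are at distance more than $s$. For fixed $p$ and $s=2p+2$, Guruswami and Onak \cite{go} show that this needs $n^{1+\Omega(1/p)}$ bits with $p$ passes.

\subsection{Open Problems}

Our theorem does not cover relations of higher arity. The usual reduction to a binary language introduces a variable for each constraint, so it does not preserve streaming space.

Our algorithm uses unrestricted computation between passes, and the number of passes grows quickly with the domain. Can it be made to run in polynomial time whenever $\CSP(\Gamma)$ is tractable? What is the least number of passes for a given language?

Finally, the hard side may split when polynomially many passes are allowed. Which binary languages need $\Omega(n^2/p)$ bits for every number $p$ of passes?

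\end{document}
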